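# Creep of a driven interface in a random potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a one-dimensional interface which evolves by heat-bath dynamics in an i.i.d. potential and is pushed by a constant force $f$. The creep law, predicted in the 1980s, says that its speed vanishes like $\exp(-f^{-1/4})$ as $f\to0$. We prove this law, up to powers of $\ln(1/f)$ in the exponent, for the infinite interface in a log-gamma potential whose shape parameter is a large enough constant. In particular, the speed is positive for every $f>0$ but vanishes faster than any power of $f$. We also show that some restriction on the shape parameter is necessary.

## 1. Introduction

A basic question about disordered media is how an elastic interface, such as a magnetic domain wall, responds to a small force $f$. At zero temperature the impurities pin it. At positive temperature it advances by thermal activation, a motion known as creep. Ioffe and Vinokur [13] and Feigel'man, Geshkenbein, Larkin and Vinokur [8] predicted a speed of order $\exp(-f^{-\mu})$, where $\mu=1/4$ for a line in a planar random potential.

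Their reasoning is as follows. A piece of length $L$ has competing positions at distance $L^{2/3}$ from each other, which should be separated by barriers of order $L^{1/3}$; see [12, 17]. The work $fL^{5/3}$ of the force is comparable to these barriers when $L=f^{-3/4}$. The prediction is supported by renormalization group calculations [4] and by experiments [15]. A review can be found in [9].

The mathematical results on driven interfaces in random media that we know of concern motions without thermal activation. They give pinning for small forces [5], positive speed for large forces [6], and a finite-size criterion for positive speed [2]. The static exponents $1/3$ and $2/3$ are known for the log-gamma polymer [20]. To our knowledge, the creep law has not been proved in any such model.

Our starting point is the strategy by which Fribergh [10], building on [11], characterized ballisticity for biased random walks among conductances that are not uniformly elliptic. There, the state space is split into a good part, on which explicit paths give a spectral gap, and a sparse bad part, on which only crude bounds are available. One then shows that the time lost in the bad part is integrable enough. A driven interface is also a biased reversible walk without uniform ellipticity, but its state space is infinite-dimensional.

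The purpose of this paper is to carry out this strategy for the interface, precisely enough to identify the exponent $1/4$.

## 2. Model

Let $\mathbb L=\{(x,y)\in\mathbb Z^2: x+y\text{ even}\}$. An *interface* is a function $h:\mathbb Z\to\mathbb Z$ with $(x,h(x))\in\mathbb L$ and $|h(x+1)-h(x)|=1$ for all $x$.

We write $G_r$ for a gamma variable with shape $r$ and scale $1$. Fix $\theta>0$. The potential $(\omega(u))_{u\in\mathbb L}$ is i.i.d., with $e^{\omega(u)}$ distributed as $\theta/G_\theta$. For a force $f\ge0$, the formal Gibbs weight of $h$ is
$$\exp\sum_x\big(\omega(x,h(x))+fh(x)\big).\tag{2.1}$$

Each column $x$ carries a rate one Poisson clock, and each ring carries an independent uniform mark $U\in[0,1]$. When the clock at $x$ rings:

1. if $h(x-1)\ne h(x+1)$, nothing happens;
2. if $h(x-1)=h(x+1)=y$, then $h(x)$ is set to $y+1$ when
$$U\le\frac{e^{\omega(x,y+1)+f}}{e^{\omega(x,y+1)+f}+e^{\omega(x,y-1)-f}},$$
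and to $y-1$ otherwise.

The process $(h_t)$ starts from the flat interface $h_0(x)=x\bmod 2$. We denote by $\mathbb P$ the joint law of the potential, the clocks and the marks.

## 3. Results

Our main result is the following.

**Theorem 3.1.** *There exists $\theta_0$ with the following property. For every $\theta\ge\theta_0$ there are $c,C,f_0>0$ such that, for $0<f\le f_0$, $\mathbb P$-a.s.,*
$$\exp\Big(-Cf^{-1/4}\ln^{3/4}\tfrac1f\Big)\le\liminf_{t\to\infty}\frac{h_t(0)}t\le\limsup_{t\to\infty}\frac{h_t(0)}t\le\exp\Big(-cf^{-1/4}\ln^{-1/2}\tfrac1f\Big).$$

The two bounds are Propositions 8.1 and 9.1. By monotonicity, the lower limit is positive for every $f>0$. Note that $\theta$ stays fixed as $f\to0$. Some condition on it is needed:

**Proposition 3.1.** *If $\theta<2$, then $\limsup h_t(0)/t\le0$, $\mathbb P$-a.s., for every $f$.*

We do not prove that $h_t(0)/t$ converges, and we do not identify the best $\theta_0$. The exact solvability of the potential enters only through Section 5.

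Three kinds of traps are involved:

1. typical barriers, of length about $f^{-3/4}$, which produce the creep law;
2. single sites of very high potential, which act like the high conductances of [10] and cause Proposition 3.1;
3. rare stretches of atypical free energy, of any intermediate length.

The third kind is the main difficulty. The force acting on such a stretch may not release it quickly enough. We let the rest of the interface advance instead, so that the stretch is pulled out by its neighbors.

The paper is organized as follows. Section 4 contains notations. Section 5 gives free energy estimates with their dependence on $\theta$. Section 6 contains the spectral gap estimate. Section 7 bounds the tail of the time spent in traps. The two bounds on the speed are proved in Sections 8 and 9.

## 4. Notations

A *segment* is a pair of sites $u=(x,y)$, $v=(x',y')$ of $\mathbb L$ with *length* $n=x'-x\ge1$ and *slope* $s=(y'-y)/n\in[-1,1]$. Its *chord* is the affine function through $u$ and $v$. Summing over paths from $u$ to $v$, we set
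$$Z(u,v)=\sum_h\exp\sum_{x<j\le x'}\omega(j,h(j)),\qquad F(u,v)=\ln Z(u,v).$$
If $u'$ is above $u$ and $v'$ is above $v$, in the same columns, then exchanging two paths at their first meeting gives
$$Z(u,v')Z(u',v)\le Z(u,v)Z(u',v').\tag{4.1}$$

Let $\pi^f=\pi^f_{u,v}$ be the law on paths from $u$ to $v$ given by (2.1). It is reversible for the dynamics with frozen ends, whose Dirichlet form is $\mathcal E^f(\varphi)=\sum_j\pi^f[\operatorname{Var}_j\varphi]$. Here $\operatorname{Var}_j$ is the conditional variance given all heights except $h(j)$.

The construction of Section 2 preserves the pointwise order. It is also increasing in the frozen end values and in the force, even when the force depends on the column. The laws $\pi^f_{u,v}$ inherit these monotonicities.

We will use the *censoring inequality* of Peres and Winkler [18] in the following form. Consider the dynamics on a finite interval, started from a law whose density with respect to $\pi^f$ is decreasing. If we ignore the rings in a prescribed set of columns and times, then the law at any given time becomes stochastically smaller.

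Except in Section 9.3, $\theta$ is larger than an absolute constant. In Sections 5–8, the constants $c,C$ are **independent of $\theta$**, although the meaning of "$L$ large" or "$f$ small" may depend on it.

## 5. Free energy of segments

Let $\psi$ be the digamma function, and set
$$\chi(\alpha)=\ln\theta-\psi(\alpha\theta),\qquad M_s(\alpha)=\tfrac{1+s}2\chi(\alpha)+\tfrac{1-s}2\chi(1-\alpha),\qquad\gamma(s)=\min_{[1/8,7/8]}M_s .$$
Denote the minimizer by $\alpha(s)$. As $\theta\to\infty$, the function $\chi$ and its derivatives converge locally uniformly to $-\ln$ and its derivatives. Hence $c\le M_s''\le C$ on $[1/20,19/20]$, and $\gamma$ is even, concave, bounded and Lipschitz, uniformly in $\theta$.

For $|s|\le1/2$ we have $\alpha(s)\in[1/5,4/5]$ and $2\gamma'(s)=\chi(\alpha(s))-\chi(1-\alpha(s))$. Moreover,
$$-C(s'-s)^2\le\gamma(s')-\gamma(s)-\gamma'(s)(s'-s)\le-c(s'-s)^2\qquad(|s'|\le1).\tag{5.1}$$

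Put $\Delta(n,m)=C_0(m+n^{1/3}m^{2/3})$. A segment of length $n$ and slope $s$ is *$m$-typical* if:

1. $\sum|\omega|\le C_0(n+m)$ along each of its paths, both ends included;
2. $F\le n\gamma(s)+\Delta(n,m)$;
3. $F\ge n\gamma(s)-\Delta(n,m)$, in case $|s|\le1/2$.

Throughout this section, $m\ge1\vee\frac12\ln n$. Our aim is to show:

**Proposition 5.1.** *For a suitable absolute constant $C_0$, a segment of length $n$ fails to be $m$-typical with probability at most $Cn^2e^{-\theta m}$.*

Estimates of this type are known for fixed $\theta$; see [1, 14]. We give a proof because the factor $\theta$ in the exponent is essential later.

### 5.1. Stationary solutions

Let $R_\alpha=G_{(1-\alpha)\theta}/G_{\alpha\theta}$, with independent gamma variables. Fix $\alpha_+,\alpha_-\in(0,1)$. Let $\mathcal Z(0,0)=1$, and let the ratios $\mathcal Z(0,k+2)/\mathcal Z(0,k)$, for even $k$, be independent of each other and of $\omega$. They have the law of $R_{\alpha_+}$ for $k\ge0$ and of $R_{\alpha_-}$ for $k<0$. For $v$ to the right of column $0$, set
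$$\mathcal Z(v)=\sum_k\mathcal Z(0,k)\,Z((0,k),v)=\mathcal Z^+(v)+\mathcal Z^-(v),$$
where $\mathcal Z^+$ collects the terms with $k>0$.

When $\alpha_+=\alpha_-=\alpha$, we call $\mathcal Z$ *stationary with parameter $\alpha$*. In our coordinates, Seppäläinen's Burke property [20, Theorem 3.3] then states two facts:

- The successive ratios of $\mathcal Z$ going up any column are i.i.d. copies of $R_\alpha$.
- The ratios $\mathcal Z(x+1,y-1)/\mathcal Z(x,y)$ along any descending diagonal are i.i.d. copies of $\theta/G_{(1-\alpha)\theta}$.

Direct integration gives
$$\ln\mathbb E\big[(\theta/G_{\beta\theta})^{\theta t}\big]=\theta\int_{\beta-t}^\beta\chi,\qquad\ln\mathbb E\big[R_\beta^{\theta t}\big]=\theta\int_{\beta-t}^\beta\big(\chi(\alpha)-\chi(1-\alpha)\big)\,d\alpha .\tag{5.2}$$

The next identity and its use for tail bounds go back to [19, 7, 14].

**Lemma 5.1.** *For $v=(n,sn)$, we have $\ln\mathbb E\big[\mathcal Z(v)^{\theta(\alpha_+-\alpha_-)}\big]=\theta n\int_{\alpha_-}^{\alpha_+}M_s$.*

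*Proof.* Let $p=n(1+s)/2$ and $\lambda=\theta(\alpha_+-\alpha_-)$. Tilting the measure by $\mathcal Z(0,2p)^\lambda$ changes the parameter of the first $p$ ratios from $\alpha_+$ to $\alpha_-$. All the initial data that influence $\mathcal Z(v)$ are then stationary. So $\mathcal Z(v)/\mathcal Z(0,2p)$ is a product of $n$ independent copies of $\theta/G_{(1-\alpha_-)\theta}$. Apply (5.2) to both factors. ∎

### 5.2. Tail estimates

**Lemma 5.2.** *For $C_0$ large, each of conditions 1 and 2 fails with probability at most $e^{-\theta m}$.*

*Proof.* By (5.2), $\mathbb E[e^{\theta|\omega(u)|/2}]\le e^{C\theta}$. A union bound over at most $2^n$ paths gives the first claim.

Let $\eta=\frac1{20}\wedge(m/n)^{1/3}$. There is an interval $[\alpha_-,\alpha_+]$ of length $\eta$, having $\alpha(s)$ as an endpoint, on which $M_s\le\gamma(s)+C\eta^2$. Since $Z((0,0),v)\le\mathcal Z(v)$, Lemma 5.1 and Markov's inequality give
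$$\mathbb P\big[F\ge n\gamma(s)+Cn\eta^2+m/\eta\big]\le e^{-\theta m}.\qquad∎$$

**Lemma 5.3.** *There is an absolute constant $A_0$ such that the following holds. Let $v=(n,sn)$ with $|s|\le1/2$, and let $d=n^{1/3}m^{2/3}$. Assume that $\eta:=A_0(m/n)^{1/3}\le1/20$, and let $\mathcal Z$ be stationary with parameter $\alpha(s)-2\eta$. Outside an event of probability $Cne^{-\theta m}$, we have $\mathcal Z^+(v)\ge\mathcal Z^-(v)$, and some $k>0$ satisfies*
$$F((0,k),v)\ge n\gamma(s)-k\gamma'(s)-Cd .$$

*Proof.* Let $\tilde{\mathcal Z}$ have the same initial data as $\mathcal Z$ for $k\ge0$, but with $\alpha_-=\alpha(s)-\eta$. Then $\tilde{\mathcal Z}^+=\mathcal Z^+$. Apply Lemma 5.1, whose exponent is now $-\theta\eta$. Since $M_s\ge\gamma(s)+c\eta^2$ on the range of integration and $\eta d\ge m$, we have, with probability at least $1-e^{-\theta m}$,
$$\ln\tilde{\mathcal Z}(v)\ge n\gamma(s)+(cA_0^2-1)d .$$

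Next use (5.2) with $t=\pm\eta$, together with the maximal inequality for exponential supermartingales. Outside an event of probability $3e^{-\theta m}$,
$$\ln\mathcal Z(0,k)\le k\gamma'(s)+C\eta k+d\quad(k>0),\qquad\ln\mathcal Z(0,k),\ \ln\tilde{\mathcal Z}(0,k)\le k\gamma'(s)+d\quad(k\le0).$$
By Lemma 5.2 and (5.1), outside an event of probability $(n+1)e^{-\theta m}$ we have, for all $k$,
$$F((0,k),v)\le n\gamma(s)-k\gamma'(s)-ck^2/n+Cd.\tag{5.3}$$

Thus $\mathcal Z^-(v)$ and $\tilde{\mathcal Z}^-(v)$ are at most $e^{n\gamma(s)+C'd}$, where $C'$ does not depend on $A_0$. For $A_0$ large, it follows that $\mathcal Z^+(v)$ exceeds both $\mathcal Z^-(v)$ and $(n+1)e^{n\gamma(s)}$.

One term of $\mathcal Z^+(v)$ is therefore at least $e^{n\gamma(s)}$. For the corresponding $k$,
$$F((0,k),v)\ge n\gamma(s)-k\gamma'(s)-C\eta k-d .$$
Comparing with (5.3) gives $k\le C\eta n$, so that $\eta k\le Cd$. ∎

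*Proof of Proposition 5.1.* Only condition 3 remains. If $n\le Cm$, it follows from condition 1 after enlarging $C_0$. Otherwise Lemma 5.3 applies.

For any segment of length $n$ and slope $s'$, let $\tilde F=F-n[\gamma(s)+\gamma'(s)(s'-s)]$. Lemma 5.3 provides $u'$ above $u$ with $\tilde F(u',v)\ge-Cd$. Its mirror image provides $v'$ above $v$ with $\tilde F(u,v')\ge-Cd$. Here the reflection changes which end weight is counted, and this costs at most $Cm$ outside an event of probability $Cne^{-\theta m}$.

By Lemma 5.2 and a union bound, $\tilde F(u',v')\le Cd$. The affine terms cancel in (4.1), so
$$\tilde F(u,v)\ge\tilde F(u,v')+\tilde F(u',v)-\tilde F(u',v')\ge-Cd.\qquad∎$$

## 6. Spectral gap estimate away from steep slopes

A nearly maximal slope leaves the interface little freedom, and the relaxation of such configurations can be much slower than $\exp(n^{1/3})$. We treat them as the bad part of the state space, and we build explicit paths in the good part. The recursion is a two-block argument (see [16]). The idea of bounding barriers by moving the line scale by scale appears in [17].

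Let $B$ be large. A segment $(u,v)$ of length $n\ge B$ is *$B$-regular* if there is $m\ge\frac12\ln n$, with $n^{1/3}m^{2/3}\le2B$, such that any two sites on a common path from $u$ to $v$ form an $m$-typical segment. In this section $(u,v)$ is $B$-regular, its slope satisfies $|s|\le1/4$, and
$$w=\sqrt{nB}.$$
Note that $\ln n\le CB$ and $\Delta(n,m)\le CB$.

### 6.1. Equilibrium

**Lemma 6.1.**

1. *Let $u',v'$ lie on a path from $u$ to $v$, and have a slope in $[-1/2,1/2]$. Under $\pi^0_{u',v'}$, the path deviates from its chord by $z$ or more with probability at most $e^{CB-cz^2/n}$.*
2. *A site in the middle third of the columns, at vertical distance $z\le n/20$ from the chord of $(u,v)$, is visited with $\pi^0_{u,v}$-probability at least $e^{-CB-Cz^2/n}$.*
3. *Under $\pi^0_{u,v}$, some piece of length at least $\ell$ has slope outside $[-1/3,1/3]$ with probability at most $e^{CB-c\ell}$.*

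*Proof.* The probability of visiting one or two given sites is a product of two or three partition functions, divided by one partition function. Insert conditions 2 and 3 of typicality and apply (5.1) at the slope of the whole segment. The linear terms cancel. For the upper bounds, sum over the at most $Cn^4\le e^{CB}$ choices of sites. ∎

We fix an absolute constant $a\ge1$ such that the bound in item 1 is at most $e^{-3B}$ for $z=aw/2$.

### 6.2. A weak Poincaré inequality

**Lemma 6.2.** *For $\ell\ge B$ and any $\varphi$ with values in $[0,1]$,*
$$\operatorname{Var}_{\pi^0}\varphi\le e^{CB}\big(e^{C\ell}\mathcal E^0(\varphi)+e^{-c\ell}\big).$$

*Proof.* For an interval $J$, let $\operatorname{Var}_J$ be the conditional variance given the heights outside the interior of $J$. Put $v(J)=\pi^0[\operatorname{Var}_J\varphi]$.

*Step 1: Short intervals.* Suppose $|J|\le\ell$. There are at most $2^\ell$ paths with given ends, and they are connected by single flips. By condition 1 of typicality, their weights agree up to a factor $e^{C\ell}$. Hence $v(J)\le e^{C\ell}\mathcal E^0(\varphi)$.

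*Step 2: Splitting a long interval.* Suppose $|J|>\ell$. Divide $J=[j_0,j_3]$ into nearly equal thirds at $j_1$ and $j_2$. Set $J'=[j_0,j_2]$ and $J''=[j_1,j_3]$. Let $\mathcal G$ be the event that the three pieces have slopes in $[-1/3,1/3]$. We claim that
$$v(J)\le e^{C|J|^{1/3}m^{2/3}}\big(v(J')+v(J'')\big)+\pi^0[\mathcal G^c].\tag{6.1}$$

Condition on the heights outside the interior of $J$, and write $E$ for the resulting expectation. Let
$$Y=(h(j_1),h(j_2)),\qquad\bar\varphi(Y)=E[\varphi\mid Y],\qquad\mathcal D=E[\operatorname{Var}_{J'}\varphi+\operatorname{Var}_{J''}\varphi].$$
Given $Y$, the three pieces are independent, so $E[\operatorname{Var}(\varphi\mid Y)]\le\mathcal D$. By the Markov property of the path, $\bar\varphi-E[\bar\varphi\mid Y_2]$ is the conditional expectation given $Y$ of $\varphi-E_{J'}\varphi$, where $E_{J'}$ averages over the interior of $J'$. Hence $E[\operatorname{Var}(\bar\varphi\mid Y_2)]\le\mathcal D$, and the same holds with $Y_1$.

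Let $p$ be the law of $Y$. If $z$ and $z'$ differ in a single coordinate, we obtain
$$\big(p(z)\wedge p(z')\big)\big(\bar\varphi(z)-\bar\varphi(z')\big)^2\le2\mathcal D.\tag{6.2}$$

Join two values $y,y'\in\mathcal G$ by at most $C|J|$ steps, each changing one coordinate by $2$, while staying within bounded distance of the straight line from $y$ to $y'$. All the slopes met belong to $[-1/2,1/2]$. In this range $\ln p$ is within $3\Delta(|J|,m)$ of a concave Lipschitz function. So every intermediate point $z$ satisfies
$$p(z)\ge e^{-C\Delta(|J|,m)}\big(p(y)\wedge p(y')\big).$$

By (6.2),
$$p(y)p(y')\big(\bar\varphi(y)-\bar\varphi(y')\big)^2\le C|J|^2e^{C\Delta(|J|,m)}\mathcal D.$$
Sum this over the at most $C|J|^4$ pairs. The pairs with a value outside $\mathcal G$ contribute at most the conditional probability of $\mathcal G^c$ to the variance of $\bar\varphi$. Finally, $\ln|J|\le2m$ and $m\le3B\le3|J|$. This proves (6.1).

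*Step 3: Conclusion.* Iterate (6.1) until all lengths are at most $\ell$. Lengths decrease geometrically, so the factors along any branch have product at most $e^{CB}$. The number of intervals is at most $n^C\le e^{CB}$. Apply Step 1 to the last intervals and Lemma 6.1(3) to the error terms. ∎

### 6.3. Local moves

For large $L$, set
$$B=L^{1/3}\ln^{2/3}L,\qquad f_L=A_1B^{1/2}L^{-3/2},\qquad A=14a.\tag{6.3}$$
Fix a column $x_0$ in the middle third of $(u,v)$. Let $V_z$ be the function through $u$ and $v$ which is affine on each side of $x_0$ and lies at height $z$ above the chord at $x_0$.

**Lemma 6.3.** *There are absolute constants $A_1,C_1,C_2$ such that the following holds for large $L$. Let $f=f_L$, $C_1B\le n\le2L$ and $T\ge e^{C_2B}$. Run the dynamics with frozen ends on the columns of $(u,v)$, from any path lying above $V_{-Aw}+aw$. With probability at least $1-e^{-B}$, the path at time $T$ lies above:*

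1. *$V_0-aw$, in all cases;*
2. *$V_{Aw}-aw$, if $n=2L$ and $x_0$ is the midpoint.*

*Proof.* We take $C_1$ large enough that $21Aw\le n/20$. Let $\mathcal T$ be the increasing event in the conclusion.

*Step 1: We have $\pi^f_{u,v}[\mathcal T]\ge1-e^{-2B}$.* In the first case this follows from monotonicity in $f$ and Lemma 6.1(1).

In the second case, keep the force only on the set $I$ of columns within distance $L/2$ of $x_0$. This lowers the law. Measure heights from the chord. By Lemma 6.1, with $\pi^0$-probability at least $e^{-CB}$ the path passes near height $20Aw$ at $x_0$ and exceeds $8Aw$ throughout $I$. So, under the modified law, the probability of staying below $4Aw$ throughout $I$ is at most
$$\exp(CB-4AwfL)=\exp(CB-4\sqrt2AA_1B).$$
We choose $A_1$ so that this is at most $e^{-3B}$.

Now condition on a height at least $4Aw$ in a given column of $I$. The two sides dominate zero-force paths through the highest site of that column below height $4Aw$. The two chords of these paths form a concave function above $V_{Aw}$. By Lemma 6.1(1), $\mathcal T$ fails with conditional probability at most $2e^{-3B}$. Summing over the columns of $I$ finishes this step.

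*Step 2: Comparison with zero force.* Let $S$ be the sum of the heights measured from the chord. Lemma 6.1(1) gives
$$\pi^0[e^{2f|S|}]\le e^{CB+Cf^2n^3}\le e^{CB}.$$
So $\rho=d\pi^f/d\pi^0$ satisfies $\pi^0[\rho^2]+\pi^0[1/\rho]\le e^{CB}$. The single-site variances for the two forces agree up to a factor $e^{2f}$. By the Cauchy–Schwarz inequality, for $0\le\varphi\le1$,
$$\mathcal E^0(\varphi)\le e^{CB}\mathcal E^f(\varphi)^{1/2}.\tag{6.4}$$

*Step 3: Relaxation.* Let $\nu$ be $\pi^0$ conditioned on $\{h\le V_{-Aw}+aw\}$. By Lemma 6.1(1) and (2), $\nu\le e^{CB}\pi^0$. By monotonicity it suffices to treat the dynamics with ends $u,v$ started from $\nu$.

Let $\varphi(h)$ be the probability of $\mathcal T$ at time $T$ when starting from $h$. Then $\pi^f[\varphi]=\pi^f[\mathcal T]$, and the spectral theorem gives $\mathcal E^f(\varphi)\le1/T$. By Lemma 6.2 and (6.4),
$$|\nu[\varphi]-\pi^f[\varphi]|^2\le e^{CB}\operatorname{Var}_{\pi^0}\varphi\le e^{CB}\big(e^{C\ell}T^{-1/2}+e^{-c\ell}\big).$$
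Take $\ell$ to be a large multiple of $B$, and then take $C_2$ large. The right side is then at most $e^{-4B}$. ∎

## 7. Time spent in traps

For even $H$, set
$$q(t,H)=\max_{x\in\{0,1\}}\mathbb P[h_t(x)<h_0(x)+H].$$
The aim of this section is the following tail bound.

**Proposition 7.1.** *If $\theta$ exceeds an absolute constant and $f$ is small, then*
$$q(t,2)\le t^{-200}\qquad\text{for all }t\ge t_0:=\exp\big(Cf^{-1/4}\ln^{3/4}\tfrac1f\big).$$

The proof has three ingredients.

1. We divide the columns into intervals, which are short where the potential is bad and have length $L$ elsewhere.
2. We construct a profile with a convex corner next to each short interval. The total angle needed is small with very high probability.
3. We push this profile upwards by local moves. The force lifts the long intervals, and the corners lift the short ones.

Moving a deterministic profile by censored local updates is a technique from [3].

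### 7.1. Bad areas

Let $L$ be a large power of $2$, and use the notation (6.3). Put
$$m(n)=(B^3/n)^{1/2},$$
so that $m(L)=\ln L$. We consider dyadic intervals $I\subset[-2L^4,2L^4]$ with $B\le|I|\le L$. Let $5I$ be the concentric interval five times as long. We call $I$ *good* if every segment with ends in $5I\times[-2L^3,2L^3]$ is $m(|I|)$-typical, and *bad* otherwise.

**Lemma 7.1.** *For every $\delta>0$,*
$$\mathbb P\Big[\sum_{I\text{ bad}}m(|I|)>\delta B\Big]\le2e^{-\theta\delta B/160}.$$

*Proof.* By Proposition 5.1, $I$ is bad with probability at most $CL^{10}e^{-\theta m(|I|)}\le e^{-\theta m(|I|)/2}$. These events are independent when the intervals $5I$ are disjoint.

Go through the bad intervals in order of increasing length. Keep $I$ whenever $5I$ is disjoint from the enlargements of the intervals already kept. A kept interval excludes at most $11$ intervals of each greater or equal length. Since $m(2n)=m(n)/\sqrt2$, the kept intervals carry at least $1/40$ of the sum.

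A union bound over the possible families of kept intervals bounds the probability by
$$e^{-\theta\delta B/160}\prod_I\big(1+e^{-\theta m(|I|)/4}\big).$$
The product has at most $CL^4$ factors, each at most $1+L^{-\theta/4}$. ∎

### 7.2. A starting law

The censoring inequality requires a starting law with decreasing density. Freeze the interface at the values of $h_0$ outside a large interval $(-X,X)$. Let $\mu$ be the Gibbs measure with force $f_L$ on this interval, conditioned on $h\le h_0$.

**Lemma 7.2.** *For large $L$, uniformly in $X$ and $x$, we have $\mathbb E\,\mu[h(x)\le-2L^2]\le e^{-L^2}$.*

*Proof.* On this event, $x$ belongs to an excursion below the level $-L^2$, of some length $n\ge2L^2$. Replace the excursion by the highest path below $h_0$ with the same ends. The sum of the heights increases by at least $nL^2/2$, and the old and new paths have no interior site in common.

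We have $\mathbb E[e^{\omega(u)}]\,\mathbb E[e^{-\omega(u)}]=\theta/(\theta-1)\le2$. The expectation is therefore at most
$$\sum_{n\ge2L^2}n\,4^ne^{-f_LL^2n/2}.$$
Since $f_LL^2\to\infty$, the lemma follows. ∎

### 7.3. Proof of Proposition 7.1

We first show that, for large dyadic $L$,
$$q(t,2)\le e^{-c\theta B}\qquad\text{whenever }f\ge f_L\text{ and }t\ge L^3e^{C_2B}.\tag{7.1}$$
By monotonicity we may take $f=f_L$. Fix a small absolute constant $\delta$, and assume that $\sum_{I\text{ bad}}m(|I|)\le\delta B$.

*Step 1: The mesh.* No interval of length less than $2B$ is bad, because it would contribute more than $\delta B$. So the maximal good intervals partition $[-2L^4,2L^4]$. Let $(x_i)$ be their endpoints, in increasing order.

If $I$ is good, then so is any adjacent dyadic interval $I'$ of half its length, because $5I'\subset5I$. Hence neighboring mesh intervals have lengths within a factor $2$ of each other. Put
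$$n_i=x_{i+1}-x_{i-1},\qquad w_i=\sqrt{n_iB}.$$

Call $i$ a *corner* if $n_i<2L$. A mesh interval shorter than $L$ has a bad parent, and $\sqrt{B/n}=m(n)/B$. Therefore
$$\sum_{i\text{ corner}}\sqrt{B/n_i}\le C\delta.$$
Set $\kappa_i=36a\sqrt{B/n_i}$ at corners. We choose $\delta$ so that $\sum\kappa_i\le1/8$ and $n_i\ge C_1B$ for all $i$.

The interval $[x_{i-1},x_{i+1}]$ lies in $5I$, where $I$ is the longer of its two mesh intervals. So every segment over it, with ends at heights in $[-3L^3/2,3L^3/2]$, is $B$-regular.

*Step 2: The profile.* Define
$$g(x)=-\frac{L^2}4\sum_{i\text{ corner}}\kappa_i\Big(1-\frac{|x-x_i|}{L^2}\Big)_+^2 .$$
Then $-L^2\le g\le0$ and $|g'|\le1/16$. The derivative $g'$ jumps by $\kappa_i$ at each corner, and $|g''|\le L^{-2}$ elsewhere.

Consider the chord of $g$ over $[x_{i-1},x_{i+1}]$. At $x_i$, its height above $g$ is $O(1)$ if $i$ is not a corner. If $i$ is a corner, this height lies between $8aw_i-O(1)$ and $9aw_i+O(1)$.

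For $j\in\{0,1\}$ and $z\in\mathbb R$, let $P_{j,z}$ be the function, affine on each mesh interval, with
$$P_{j,z}(x_i)=g(x_i)+z+3a(-1)^{i-j}w_i .$$

*Step 3: One sweep.* Suppose that $h\ge P_{j,z}$, where $|z|\le L^3$. For a time $T=t/L^3$, freeze the columns $x_i$ with $i\equiv j\pmod2$. The blocks $[x_{i-1},x_{i+1}]$ with $i\not\equiv j$ then evolve separately.

In such a block, apply Lemma 6.3 with $x_0=x_i$, taking for $u$ and $v$ the sites nearest to $(x_{i\pm1},g(x_{i\pm1})+z)$. Since $w_{i\pm1}\ge w_i/\sqrt2$ and $A=14a$, Step 2 shows that $P_{j,z}\ge V_{-Aw_i}+aw_i$ at the three mesh points, and hence on the block.

We use case 1 of the lemma at corners and case 2 elsewhere. In both cases, the resulting lower bound is at least $g(x_i)+z+7aw_i-O(1)$ at $x_i$. At the ends it is at least $g(x_{i\pm1})+z-aw_i-O(1)$. So, with probability at least $1-e^{-B}$, the sweep ends with
$$h\ge P_{1-j,z+1}\quad\text{on the block}.$$
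Even if this fails, the frozen ends and the Lipschitz constraint give $h\ge P_{1-j,z-CL}$ on the block.

*Step 4: Many sweeps.* Start the finite system on $[-X,X]$ from $\mu$, and perform $L^3$ sweeps of alternating parity. This censoring schedule depends only on the potential. By Lemma 7.2, we have $h\ge P_{0,-3L^2}$ initially, except with $\mathbb P$-probability $CL^4e^{-L^2}$.

In each sweep, the interval on which we know a lower bound shrinks by at most $L$ at each end. So it always contains $0$ and $1$. The offset $z$ increases by $1$, unless some block fails, in which case we decrease it by $CL$.

Given the past, a sweep contains a failure with probability at most $CL^4e^{-B}$. Thus there are $L$ or more such sweeps with probability at most $(CL^7e^{-B})^L\le e^{-L}$. Otherwise, the final heights at $0$ and $1$ are at least $L^3-CL^2\ge3$.

By the censoring inequality, the same probability bound holds for the uncensored dynamics started from $\mu$. By monotonicity it holds for the dynamics started from $h_0$. Letting $X\to\infty$ and using Lemma 7.1 proves (7.1).

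*Step 5: Conclusion.* Write $B_L$ for $B$, and choose $C_3$ such that $L^3e^{C_2B_L}\le e^{C_3B_L}$. Let $L_0$ be the smallest large dyadic number with $f_{L_0}\le f$. Since $f_L=A_1L^{-4/3}\ln^{1/3}L$, we have
$$B_{L_0}\le Cf^{-1/4}\ln^{3/4}(1/f).$$

For $t\ge e^{C_3B_{L_0}}$, let $L$ be the largest dyadic number with $e^{C_3B_L}\le t$. Then $f_L\le f$ and $t\le e^{2C_3B_L}$. So (7.1) gives $q(t,2)\le t^{-c\theta/(2C_3)}$. As $c$ and $C_3$ are absolute, the exponent is at least $200$ for large $\theta$. ∎

## 8. Lower bound on the speed

We now turn the tail bound into a positive speed, by a renormalization in the spirit of [2]. At each scale one slow region is tolerated, and it is crossed using Proposition 7.1.

**Proposition 8.1.** *Under the assumptions of Proposition 7.1, $\liminf h_t(0)/t\ge t_0^{-5}$, $\mathbb P$-a.s.*

*Proof.* *Step 1: Local tests.* Take $x\in\mathbb Z$, $s\ge0$, $t\ge1$ and even $k,H$. Run the dynamics during $[s,s+t]$ from $h_0+k$, freezing the columns at distance at least $\lceil10t\rceil$ from $x$.

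We say that the *test* $(x,k,s)$ of type $(t,H)$ fails in either of two cases: the final height at $x$ is less than $h_0(x)+k+H$, or successive rings in consecutive columns lead from a frozen column to $x$ during $[s,s+t]$. Tests have the following properties.

1. A test fails with probability at most $q(t,H)+2e^{-t}$.
2. It depends only on the rings in $[s,s+t]$ and on the potential at heights within $12t$ of $k$.
3. If it succeeds, and $h_s\ge h_0+k$ within distance $11t$ of $x$, then $h_{s+t}(x)\ge h_0(x)+k+H$.

*Step 2: Induction.* Let $t_1=t_0^5$ and $H_1=2$. Given $t=t_j$, set
$$N=\lfloor t^{1/2}\rfloor,\qquad N'=\lceil15t^{1/4}\rceil,\qquad t_{j+1}=Nt,\qquad H_{j+1}=(N-N')H_j .$$
For small $f$, we have $1/t_1\le H_j/t_j\le2/t_1$ for all $j$. We claim that $q(t_j,H_j)\le t_j^{-20}$. For $j=1$ this follows from Proposition 7.1.

Divide $[0,t_{j+1}]$ into $N$ slots of length $t$, and each slot into $Q=\lceil t^{3/4}\rceil$ equal parts. *Long* tests have type $(t,H_j)$ and start at the beginning of a slot. *Short* tests have type $(t/Q,2)$ and start at the beginning of a part. We restrict to $|x|\le12t_{j+1}$ and $0\le k\le t_{j+1}$, which leaves at most $Ct^{9/2}$ tests.

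Since $t/Q\ge t^{1/5}\ge t_0$, the probability that some short test fails is at most $Ct^{9/2-40}$. Two long tests in different slots, whose levels differ by at least $30t$, are independent. The probability that some such pair fails is at most $C(t^{9/2-20})^2$. These two probabilities add up to at most $t^{-30}\le t_{j+1}^{-20}$.

Outside these events, we maintain a bound $h\ge h_0+k$ on an interval around the origin which shrinks at speed $11$. While all long tests at the current slot and level succeed, $k$ increases by $H_j$ per slot.

At the first slot where one of them fails, we use short tests instead, for $N'$ slots or until time $t_{j+1}$. Each such slot raises $k$ by $2Q$, so $N'$ of them raise it by at least $30t$. After that, no long test that we meet can fail. Hence $k\ge H_{j+1}$ at time $t_{j+1}$, and the claim follows.

*Step 3: Conclusion.* Consider the tests $(x,rH_j,rt_j)$ of type $(t_j,H_j)$, with $|x|\le12t_{j+2}$ and $rt_j\le t_{j+2}$. The probability that one of them fails is at most $Ct_j^{9/2-20}$, which is summable. So, almost surely for large $j$,
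$$h_{rt_j}(0)\ge rH_j\ge rt_j/t_1\qquad\text{whenever }rt_j\le t_{j+2}.$$
For $t\in[t_{j+1},t_{j+2}]$, the clock at $0$ rings $o(t)$ times during $[t-t_j,t]$. This proves the proposition. ∎

## 9. Upper bound on the speed

In this section constants may depend on $\theta$. Our aim is to show:

**Proposition 9.1.** *For small $f$, $\limsup h_t(0)/t\le\exp(-cf^{-1/4}\ln^{-1/2}\frac1f)$, $\mathbb P$-a.s.*

We first find local barriers which hold the interface even when it is pulled up from both sides. They come from the free energy as a function of a single height, as suggested in [17]. We then link the barriers by a percolation argument, as was done at zero temperature in [5].

For even $n$, set
$$B=n^{1/3}\ln^{2/3}n,\qquad b=B/\ln n,$$
and let $H$ be the smallest even integer larger than $a\sqrt{2nB}$. We take for $n$ the largest even integer with $36fnH\le b$. Then
$$n\asymp f^{-3/4}\ln^{-1/2}\tfrac1f,\qquad b\asymp f^{-1/4}\ln^{-1/2}\tfrac1f,\qquad H\asymp b^2\ln n,\qquad H/n\asymp1/b .$$

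### 9.1. Barriers

Let $u=(-n,0)$ and $v=(n,0)$. For even $y^*\in[-7H,-6H]$, let $\mathcal A(y^*)$ be the set of paths from $u$ to $v$ such that:

1. $-7H\le h(0)\le y^*$;
2. $-8H\le h\le H$ everywhere;
3. $h(x)\le-2H$ for $|x|\le n/2$.

Its *top* consists of the paths which can leave it by one upward flip. We say that there is a *barrier* if, for some $y^*$, the top has probability at most $e^{-b/3}$ under $\pi^f_{u,v}[\,\cdot\mid\mathcal A(y^*)]$. This event depends only on the potential in $[-n,n]\times[-8H,H]$.

**Lemma 9.1.** *The probability that there is a barrier tends to $1$ as $f\to0$.*

*Proof.* By Proposition 5.1 with $m=\ln n$, the segment $(u,v)$ is $B$-regular with probability tending to $1$. Write $v_y=(0,y)$ and
$$\Phi(y)=F(u,v_y)+F(v_y,v).$$

*Step 1: With probability tending to $1$, there are $y'<y^*$ in $[-7H,-6H]$ with $\Phi(y^*)\le\Phi(y')-b$.*

Apply Lemma 5.3 with $m=\ln n$ to the segment $(u,v_{-7H})$, placing the initial data in the column of $u$. By (4.1), the ratio $\mathcal Z^+(v_y)/\mathcal Z^-(v_y)$ is nondecreasing in $y$. So, with probability tending to $1$, we have $\mathcal Z^+(v_y)\ge\mathcal Z(v_y)/2$ throughout $[-7H,-6H]$. Using (4.1) again, for $y<\bar y$ in this range,
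$$\frac{Z(u,v_{\bar y})}{Z(u,v_y)}\le\frac{\mathcal Z^+(v_{\bar y})}{\mathcal Z^+(v_y)}\le2\,\frac{\mathcal Z(v_{\bar y})}{\mathcal Z(v_y)}.\tag{9.1}$$

By the Burke property, $\ln\mathcal Z(v_y)$ is a random walk in $y$. Its steps have mean $O(1/b)$, variance bounded above and below, and bounded third absolute moment.

Take $M=\lfloor\ln n\rfloor$ consecutive intervals of $\lfloor H/(2M)\rfloor\asymp b^2$ steps inside $[-7H,-6H]$. Let $b\xi_j$ and $br_j$ be the increments of $\ln\mathcal Z(v_y)$ and of $F(v_y,v)$ over the $j$th interval. The $\xi_j$ are i.i.d. and independent of $(r_j)$. They have bounded mean and variance. By the central limit theorem, they fall below any fixed level with probability bounded away from $0$. Regularity and (5.1) give
$$\sum_jr_j\le CB/b\le C'M.$$

By (9.1), it is enough to find $j$ with $\xi_j+r_j\le-2$. Condition on $(r_j)$ and fix a large $K$.

- If some $r_j$ is less than $-K$, then this $j$ works with probability at least $1-C/K^2$.
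- Otherwise, at least $M/(K+C'+1)$ indices have $r_j\le C'+1$. Each of them works independently with probability bounded below.

Let $f\to0$, and then $K\to\infty$.

*Step 2: The top has small probability.* Under $\pi^0$, given $h(0)=y\in[-7H,y^*]$, Lemma 6.1(1) keeps the path within $H/2$ of its two chords with probability at least $1-2e^{-3B}$. Such a path belongs to $\mathcal A(y^*)$, and it can be in the top only if $y=y^*$.

The law of $h(0)$ under $\pi^0$ is proportional to $e^{\Phi}$. So the top has probability at most $2e^{-b}+4e^{-3B}$ under $\pi^0[\,\cdot\mid\mathcal A(y^*)]$. On $\mathcal A(y^*)$ the sum of the heights varies by at most $18nH$. The force therefore multiplies this bound by at most $e^{18fnH}\le e^{b/2}$. ∎

### 9.2. Proof of Proposition 9.1

Call $(i,k)\in\mathbb Z^2$ *good* if the translate by $(in,(k+2)H)$ of the configuration above has a barrier, and *bad* otherwise. These events have a bounded range of dependence. For $k\ge1$, set
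$$\tau(i,k)=\inf\{t:h_t(x)>kH\text{ for some }x\text{ with }|x-in|\le n/2\}.$$

*Step 1: How a barrier is passed.* Let $(i,k)$ be good, with $k>7$. Put
$$\sigma=\min_{|i'-i|\le1}\tau(i',k-7),\qquad\rho=\min_\pm\tau(i\pm1,k+2).$$
At time $\sigma$, the interface over $[(i-1)n,(i+1)n]$ lies below $(k-6)H$. It is therefore below every path in the translated set $\mathcal A$.

At this time, start an auxiliary path from an independent sample of $\pi^f[\,\cdot\mid\mathcal A]$. Let it evolve with the same clocks and marks, with frozen ends, suppressing all flips that would leave $\mathcal A$. This process is stationary. Let $\beta$ be the first time at which an upward flip is suppressed. With $T=e^{b/4}$, conditionally on the potential and on the past up to $\sigma$,
$$\mathbb P[\beta-\sigma<T]\le2nTe^{-b/3}=:\varepsilon,\tag{9.2}$$
and $\varepsilon\to0$ as $f\to0$.

Suppressing downward flips preserves the order. So the interface stays below the auxiliary path until time $\beta\wedge\rho$. Consequently, when $\tau(i,k)<\infty$, we have $\tau(i,k)\ge\beta$ if $\beta\le\rho$, and $\tau(i,k)>\rho$ otherwise.

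*Step 2: Going back in time.* Start from $(0,k_0)$, where $k_0$ is large and $\tau(0,k_0)<\infty$. From the current index $(i,k)$, move as follows, stopping as soon as $k\le7$.

1. If $(i,k)$ is bad, go to $(i,k-1)$.
2. If it is good and $\rho<\beta$, go to the index $(i\pm1,k+2)$ which realizes $\rho$.
3. If it is good and $\beta\le\rho$, go to an index $(i',k-7)$ which realizes $\sigma$. We call this step a *crossing*. It is *quick* if $\beta-\sigma<T$.

Along this sequence $\tau$ never increases, and it decreases strictly at steps of the second kind. So the sequence is self-avoiding. There are at most $6^N$ possibilities for its first $N$ steps.

By Lemma 9.1 and finite-range dependence, the probability that one of them contains more than $N/2$ bad indices is at most $e^{-N}$, for small $f$.

The time intervals $[\sigma,\beta]$ of the crossings are ordered and do not overlap. By (9.2) and the strong Markov property, the probability that the sequence follows a given route with quick crossings at $r$ given steps is at most $\varepsilon^r$. So more than $N/36$ quick crossings occur among the first $N$ steps with probability at most $12^N\varepsilon^{N/36}\le e^{-N}$.

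By the Borel–Cantelli lemma, neither event occurs for large $N$ and $k_0\le7N+7$.

*Step 3: Conclusion.* Let $k_N$ be the second coordinate after $N$ steps. Let $N_1$ and $N_3$ count the steps of the first and third kinds. Each crossing which is not quick lowers $\tau$ by at least $T$. Thus $N_3\le N/36+\tau(0,k_0)/T$, and
$$k_N-k_0=2N-3N_1-9N_3\ge\frac N4-\frac{9\,\tau(0,k_0)}T.\tag{9.3}$$

The sequence must stop. Otherwise, by (9.3), for every large $N$ the interface would exceed height $NH/5$ within distance $(N+1)n$ of the origin, before the fixed time $\tau(0,k_0)$. This is impossible, since the largest number of rings among these columns in a bounded time is almost surely $o(N)$.

When the sequence stops, $k_N\le k_0$ and $N\ge(k_0-7)/7$. Then (9.3) gives $\tau(0,k_0)\ge T(k_0-7)/252$ for all large $k_0$. Hence
$$\limsup\frac{h_t(0)}t\le\frac{252H}T\le e^{-b/5}.\qquad∎$$

### 9.3. Zero speed for heavy tails

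*Proof of Proposition 3.1.* Choose $\epsilon>0$ with $\theta(1+2\epsilon)<2$. The box $[-R,R]\times[2,R]$ contains at least $cR^2$ disjoint pairs of sites $(x,y),(x,y+2)$. For each pair and $r\ge1$, the ratio $e^{\omega(x,y)-\omega(x,y+2)}$ exceeds $r$ with probability at least $cr^{-\theta}$. So some pair has ratio at least $R^{1+2\epsilon}$, except with probability $\exp(-R^c)$.

For this pair, the jump of $h(x)$ from $y$ to $y+2$ has rate at most $e^{2f}R^{-1-2\epsilon}$. Until it occurs, $h(x)\le R$, and so $h(0)\le2R$. Therefore
$$\mathbb P\Big[\sup_{t\le R^{1+\epsilon}}h_t(0)>2R\Big]\le CR^{-\epsilon}.$$
Apply the Borel–Cantelli lemma along dyadic values of $R$. ∎
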